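\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\oO}{\overline\Omega}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title{Linear Parabolic Equations with\\ Arbitrary Analytic Degeneration}
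\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove maximal $L_p$ regularity for second order parabolic equations with analytic coefficients and a nonnegative diffusion matrix. The matrix may degenerate anywhere, in any directions, and to any order, and the drift need not be controlled by it. Along the boundary, which may have corners, diffusion and drift are assumed to be tangential. Every analytic second order operator subordinate to the diffusion maps the solution into $L_p$. We obtain the same local estimate for smooth operators satisfying the bracket condition of Ole\u{\i}nik and Radkevi\v c, which extends the Rothschild--Stein estimate beyond sums of squares. For general smooth coefficients it is false.
\end{abstract}

\section{Introduction}\label{sec-I}

Sharp solvability theorems for degenerate parabolic equations usually start from a prescribed pattern of degeneration, such as a power of the distance to the boundary or a given system of vector fields. We show that no such pattern is needed if the coefficients are analytic. Our general theorem is set on uniformly regular Riemannian manifolds. This introduction describes what it gives in Euclidean space.

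Let $h_1,\dots,h_k$ be analytic functions on an open subset $U$ of $\R^n$. (Analytic means real-analytic, and all coefficients are real.) We suppose that
\[
\oO:=\{\,x\in U\ ;\ h_1(x)\ge0,\dots,h_k(x)\ge0\,\}
\]
is compact and that, at each of its points, the gradients of those $h_i$ which vanish there are linearly independent. Its interior is $\Omega$. Balls, cubes, and simplices are examples. We fix $p\in(1,\infty)$, an interval $J:=[0,T]$, and an open interval $I\supset J$. The letter $c$ stands for constants $\ge1$ which may change from line to line.

For a matrix field $b$ we write
\[
b(\xi,\eta):=\xi\cdot b\eta,\qquad \Delta_bu:=\dv(b\na u),
\]
where $\na$ and $\dv$ act on the space variables. If $a$ is symmetric and nonnegative, then $|\xi|_a:=a(\xi,\xi)^{1/2}$. A matrix field $b$ is \emph{subordinate} to $a$, and a vector field $Y$ is \emph{subunit}, if
\[
|b(\xi,\eta)|\le c\,|\xi|_a|\eta|_a,\qquad\text{resp.}\qquad |Y\cdot\xi|\le c\,|\xi|_a,
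\]
at all points and for all $\xi,\eta$. For symmetric $b$ this means $-ca\le b\le ca$. Vector fields are identified with first order operators.

We suppose:
\begin{equation}\label{I.ass}
\begin{aligned}
\text{(i)}\quad&\text{the matrix $a$ and the vector field $V$ are analytic on }I\times U;\\
\text{(ii)}\quad&\text{$a$ is symmetric and nonnegative on }I\times\oO;\\
\text{(iii)}\quad&a\na h_i=0\text{ and }V\cdot\na h_i=0\text{ on }I\times(\oO\cap\{h_i=0\}),\ 1\le i\le k.
\end{aligned}
\end{equation}
Our problem is
\begin{equation}\label{I.P}
Pu:=\pl_tu+Vu-\Delta_au=f\ \text{ on }J\times\Omega,\qquad u(0)=0.
\end{equation}
Because of (iii) no boundary condition is imposed. We call $u\in L_p(J\times\Omega)$ a \emph{weak solution} if $\int uP^*\varphi=\int f\varphi$ for all $\varphi\in C^\infty(J\times\oO)$ vanishing near $t=T$, where $P^*$ is the formal adjoint.

\begin{theorem}\label{thm-I.MR}
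Assume \eqref{I.ass}. Let $b$ be analytic on $I\times U$ and subordinate to $a$ on $I\times\oO$. Then \eqref{I.P} has for each $f\in L_p(J\times\Omega)$ a unique weak solution, and
\begin{equation}\label{I.est}
\|(\pl_t+V)u\|_p+\|\Delta_bu\|_p+\big\||\na u|_a\big\|_p+\|u\|_p\le c\,\|f\|_p.
\end{equation}
This solution is the limit, in the norm on the left side, of functions in $C^\infty(J\times\oO)$ vanishing near $t=0$.
\end{theorem}

Now let $V=0$ and let $a$ be independent of $t$. We denote by $W_p^2(\Omega;a)$ the domain of the closure of $\Delta_a|C^\infty(\oO)$ in $L_p(\Omega)$. Maximal regularity with respect to this abstract domain is known for all symmetric Markov semigroups \cite{Lam}. The difficulty is to say what the domain is. We find that it is governed by the pointwise size of $a$.

\begin{corollary}\label{cor-I}
Let $a$ and $\wt a$ be independent of $t$ and satisfy \eqref{I.ass} with $V=0$. Then:
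\begin{itemize}
\item[\rm(i)] $W_p^2(\Omega;a)\subset W_p^2(\Omega;\wt a)$ iff $\wt a\le ca$ on $\oO$.
\item[\rm(ii)] $W_p^2(\Omega;a+\wt a)=W_p^2(\Omega;a)\cap W_p^2(\Omega;\wt a)$.
\item[\rm(iii)] The semigroup generated by $\Delta_a$ is analytic also on $L_1(\Omega)$.
\end{itemize}
\end{corollary}

Both results are proved in Section~\ref{sec-C}. They rest on a local estimate whose stationary form reads as follows. Note that every real second order operator with nonnegative characteristic form can be written as $-\Delta_a+V$, up to a zero order term.

\begin{theorem}\label{thm-I.loc}
Let $a$, $b$, and $V$ be smooth on an open set $U\subset\R^n$, with $a$ symmetric and nonnegative and $b$ subordinate to $a$. Suppose that one of the following holds:
\begin{itemize}
\item[\rm(i)] $a$, $b$, and $V$ are analytic;
\item[\rm(ii)] the Lie algebra generated by $V$ and the columns of $a$ has rank $n$ at every point.
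\end{itemize}
Then, for each compact $K\subset U$ and all smooth $u$ supported in $K$,
\begin{equation}\label{I.loc}
\|Vu\|_p+\|\Delta_bu\|_p+\big\||\na u|_a\big\|_p\le c(K)\bigl(\|Vu-\Delta_au\|_p+\|u\|_p\bigr).
\end{equation}
\end{theorem}

The proof is in Section~\ref{sec-A}.

\begin{remarks}\label{rem-I}
(a) The leading coefficients may carry factors which are merely continuous. Let $b_1,\dots,b_N$ be symmetric, analytic, and subordinate to $a$. Let $\beta_1,\dots,\beta_N$ be bounded and uniformly continuous on $I\times\Omega$ with $\sum_j\beta_jb_j\ge a/c$. Then $\pl_t+V-\sum_j\beta_j\Delta_{b_j}$ is an isomorphism from the solution space of Theorem~\ref{thm-I.MR} onto $L_p(J\times\Omega)$. A measurable subunit drift and a bounded potential can be added (see Section~\ref{sec-C}). If $V=0$ and $a$ is independent of $t$, the solution space is
\[
\bigl\{\,u\in L_p(J,W_p^2(\Omega;a))\cap W_p^1(J,L_p(\Omega))\ ;\ u(0)=0\,\bigr\}.
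\]

(b) For symmetric $b$, subordination on the interior of $K$ is necessary for \eqref{I.loc}. To see this, insert $u=e^{i\lambda\xi\cdot x}\varphi$ and let $\lambda\to\infty$.

(c) We do not treat boundary portions which are crossed by the diffusion or the drift, where boundary conditions may be required.
\end{remarks}

\begin{examples}
(a) Let $a=\sum_iX_i\otimes X_i$ with arbitrary analytic vector fields tangent to the faces of $\oO$. Taking $b=X_i\otimes X_j$ we get $X_iX_ju\in L_p$. No bracket condition is needed.

(b) Let $\Omega=\{h>0\}$ and $\Delta_a=\dv\bigl(h(h^2+q^2)\na\,\cdot\,\bigr)$ with $q$ analytic. The order of degeneration jumps from one to three on the zero set of $q$ in $\pl\Omega$.

(c) On a simplex with barycentric coordinates $x_i$ we can take
\[
a=\sum_{i<j}\alpha_{ij}(t,x)\,x_ix_j\,(e_i-e_j)\otimes(e_i-e_j),
\]
where the $\alpha_{ij}\ge0$ are analytic and may vanish anywhere. Each summand is an admissible $b$. The choice $\alpha_{ij}=1$ gives the Wright--Fisher diffusion matrix.

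(d) Motzkin's polynomial $m=x_1^4x_2^2+x_1^2x_2^4+x_3^6-3x_1^2x_2^2x_3^2$ is nonnegative but not a finite sum of squares of smooth functions. By Theorem~\ref{thm-I.loc}, each term of
$\pl_1^2+\pl_2^2+\pl_3^2+m\,\pl_4^2+x_4\pl_5$
is locally controlled in $L_p$ by the whole operator.
\end{examples}

Smoothness alone is not sufficient, even for self-adjoint operators in the plane.

\begin{example}
Fix $0\le\phi\in C_c^\infty(-1,1)$ with integral one. For $j\ge3$ put $x_j:=2^{-j}$, $L_j:=4^{-j}$, and $\xi_j:=2^{j^2}$. Then
\[
\alpha(x):=\sum_j\xi_j^{-2}L_j^{-3}\phi\bigl((x-x_j)/L_j^2\bigr)
\]
is smooth. On $|x-x_j|\le L_j$ let $v_j$ be the solution of $v_j''=\xi_j^2\alpha v_j$ which equals $1$ near the left end point. Then $1\le v_j\le c$ and $0\le v_j'\le c/L_j$. Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$ and set
\[
u_j(x,y):=\chi\bigl((x-x_j)/L_j\bigr)\chi(y)v_j(x)e^{i\xi_jy}.
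\]
We find
\[
\|(\pl_x^2+\alpha\pl_y^2)u_j\|_p+\|u_j\|_p\le cL_j^{1/p-2},\qquad \|\pl_x^2u_j\|_p\ge L_j^{2/p-3}/c.
\]
So \eqref{I.loc} fails for every $p\in(1,\infty)$, with $a=\diag(1,\alpha)$, $b=\diag(1,0)$, and $V=0$.
\end{example}

Our starting point is the paper of H.~Amann \cite{Ama20}. He treats strong degeneration in the normal direction by absorbing it into a Riemannian metric of bounded geometry, for which the operator is uniformly elliptic. Strong degeneration in all directions had been studied by V.~Vespri \cite{Ves}, K.-H.~Kim \cite{Kim}, and S.~Fornaro, G.~Metafune, and D.~Pallara \cite{FMP}. There is by now a detailed $L_p$ theory on the half-space for operators built from powers of the distance to the boundary; see G.~Metafune, L.~Negro, and C.~Spina \cite{MNS} and H.~Dong, T.~Phan, and H.V.~Tran \cite{DPT}. These papers cover boundary conditions, exponents, or rough coefficients which we do not. C.L.~Epstein and R.~Mazzeo \cite{EM} develop a H\"older theory for simple degeneration at corners. In all these works the pattern of degeneration is fixed in advance, and the operator is elliptic in the interior.

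The classical theory of general operators with nonnegative characteristic form, for which we refer to J.J.~Kohn and L.~Nirenberg \cite{KN} and O.A.~Ole\u{\i}nik and E.V.~Radkevi\v c \cite{OR}, does not give maximal estimates. In particular, hypothesis (ii) of Theorem~\ref{thm-I.loc} is shown in \cite{OR} to imply hypoellipticity, with some positive gain of derivatives. Maximal estimates are known in two situations. The first is that of sums of squares with a drift under H\"ormander's condition, due to L.P.~Rothschild and E.M.~Stein \cite{RS} and much extended in \cite{AMY,Str23}. The second is that of self-adjoint subelliptic operators. Here the geometry and the fundamental solution were found by C.~Fefferman, D.H.~Phong, and A.~S\'anchez-Calle \cite{FP,FS}, and the $L_p$ comparison of operators is due to S\'anchez-Calle \cite{San88}. These are the results closest to Theorem~\ref{thm-I.loc}. To our knowledge, part (ii) is new when there is a drift and $a$ is not a sum of squares, and part (i) is the first maximal estimate for general nonnegative $a$ which does not assume subellipticity.

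The main new step is Theorem~\ref{thm-N}. It provides coordinates in which any positive analytic matrix, however degenerate, belongs to a compact family satisfying the bracket condition. For operators given by vector fields, scaling maps with this purpose were constructed by A.~Nagel, Stein, and S.~Wainger \cite{NSW}. B.~Street \cite{Str11} removed the bracket condition from their construction, and Stein and Street \cite{SS} applied this to analytic fields by a Noetherian argument. We have no such fields at our disposal. Instead we combine the induction on the dimension of Fefferman and Phong with the Bautin ideal argument (cf.~\cite{FY}). Deriving kernel bounds from rescaled hypoelliptic estimates is an idea from \cite{NSW,San84}.

Section~\ref{sec-T} introduces the analytic families we work with, and Section~\ref{sec-N} contains the normal form. The local estimate is proved under a bracket condition in Section~\ref{sec-F} and for analytic coefficients in Section~\ref{sec-A}. In Section~\ref{sec-M} we solve the Cauchy problem on uniformly regular manifolds. The last section reduces Theorem~\ref{thm-I.MR} to this case.

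\section{Tame Families}\label{sec-T}

We put $Q_\rho:=(-\rho,\rho)^d$, the dimension being clear from the context. A set $\cF$ of real vector or matrix valued functions on a common cube is \emph{tame} if there are $\rho>0$, a compact subset $W$ of a Euclidean space, and a function $F$, analytic near $\overline Q_\rho\times W$, such that each $f\in\cF$ coincides on $Q_\rho$ with $F(\cdot,w)$ for some $w\in W$. This is stronger than uniform Cauchy estimates, since only finitely many parameters are allowed.

Assertions about a family always refer to a cube common to all its members. We shrink this cube finitely many times without further notice. We may take for $W$ the closure of the set of parameters that occur.

A tame family is relatively compact in $C^\infty(\overline Q_\rho)$, and its closure is tame. Polynomials of bounded degree with bounded coefficients form a tame family. By adding parameters we see that tameness is preserved by finite unions, sums, products, derivatives, restrictions, small translations, multiplication by bounded scalars, and composition with tame maps fixing $0$. The same holds for reciprocals if $|f(0)|\ge1/c$, and for local flows of vector fields, which depend analytically on parameters.

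The essential point is that we may also divide by small numbers. We write $|f|_N$ for the largest modulus of the components of $\pl^\alpha f(0)$, $|\alpha|\le N$.

\begin{lemma}\label{lem-T.N}
Let $\cF$ be tame.
\begin{itemize}
\item[\rm(i)] There is $N$ such that $|f|_N=0$ implies $f=0$ for $f\in\cF$, and such that the functions $f/|f|_N$, $0\ne f\in\cF$, form a tame family.
\item[\rm(ii)] A set of scalar multiples of members of $\cF$ is tame if it is uniformly bounded on some cube.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $w_0\in W$. The ring of analytic germs at $w_0$ is Noetherian. Hence the ideal generated by the components of all $\pl_x^\alpha F(0,w)$ is generated by finitely many of them, say $\gamma_1(w),\dots,\gamma_q(w)$. Let $\mathfrak a$ be the ideal they generate in the local ring of analytic germs at $(0,w_0)$, and let $\mathfrak m$ be the maximal ideal of that ring. By Taylor's formula the components of $F$ lie in $\mathfrak a+\mathfrak m^j$ for every $j$. By Krull's intersection theorem they lie in $\mathfrak a$. Thus
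\[
F(x,w)=\sum_\nu\gamma_\nu(w)G_\nu(x,w)
\]
near $(0,w_0)$, with analytic $G_\nu$. We cover $W$ by finitely many such neighborhoods and let $N$ be the largest order $|\alpha|$ needed. For $f=F(\cdot,w)$ we have $|\gamma_\nu(w)|\le|f|_N$. So we can take the numbers $\gamma_\nu(w)/|f|_N\in[-1,1]$ as additional parameters.

(ii) The closure of the family in (i) is compact, and $|g|_N=1$ for each of its members. Hence $\sup_{Q_\rho}|g|\ge1/c(\rho)$ for small $\rho$. Consequently $|\lambda f|_N\le c(\rho)\sup_{Q_\rho}|\lambda f|$ for $\lambda\in\R$ and $f\in\cF$. The given functions are therefore bounded multiples of those in (i).
\end{proof}

A tame family of maps $\Phi$ from a cube of $\R^n$ into $\R^n$ is \emph{admissible} if the $\Phi$ are injective on a common cube, $\Phi(0)=0$, and
\[
\det D\Phi=\kappa\mu,
\]
where $\kappa=\kappa(\Phi)\ne0$ is a constant and the functions $\mu$ form a tame family with $\mu(0)=1$. We can assume $1/2\le\mu\le2$. No lower bound for $|\kappa|$ is required. Compositions of admissible families are admissible.

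The pull-backs of a vector field $Y$ and of a matrix field $b$, which may depend on further variables, are
\begin{equation}\label{T.pb}
\begin{aligned}
\Phi^*Y&=(\kappa\mu)^{-1}(\adj D\Phi)(Y\circ\Phi),\\
\Phi^*b&=(\kappa\mu)^{-2}(\adj D\Phi)(b\circ\Phi)(\adj D\Phi)^\top.
\end{aligned}
\end{equation}
Hence Lemma~\ref{lem-T.N}(ii) has the following consequence.

\begin{lemma}\label{lem-T.pb}
A uniformly bounded set of pull-backs of tame vector or matrix fields by admissible maps is tame.
\end{lemma}

\section{A Normal Form Theorem}\label{sec-N}

Let $a=a(\tau,x)$ be a smooth $(n\times n)$-matrix near the origin of $\R^m\times\R^n$. We denote by $\mathfrak g(a)$ the smallest space of germs of vector fields at $0\in\R^n$ which contains the columns of all $\pl_\tau^\gamma a(0,\cdot)$ and is closed under brackets and under multiplication by smooth functions. The values of its elements at $0$ are spanned by the values of the iterated brackets of these columns.

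\begin{theorem}\label{thm-N}
Let a tame family of symmetric matrices $a(\tau,x)$ be given, all positive definite on a common cube. Then there is an admissible family of maps $\Phi_a$, acting on $x$, such that the matrices $\Phi_a^*a$ form a tame family and $\mathfrak g(\wt a)$ spans $\R^n$ at $0$ for every $\wt a$ in the closure of this family.
\end{theorem}

\begin{proof}
We use induction on $n$, for all $m$ simultaneously. For $n=0$ there is nothing to prove. We are free to split the family into finitely many parts and to change coordinates successively.

(1) We apply Lemma~\ref{lem-T.N}(i) to the functions $a(\cdot,0)$ and put
\[
\lambda:=|a(\cdot,0)|_N^{1/2}\in(0,c].
\]
Then $|a(\tau,0)|\le c\lambda^2$ on a common cube. By nonnegativity and Taylor's formula,
\[
\tr a(\tau,x)\le\tr a(\tau,x)+\tr a(\tau,-x)\le c(\lambda^2+|x|^2).
\]
So the pull-backs $\lambda^{-2}a(\tau,\lambda x)$ by the admissible maps $x\mapsto\lambda x$ are uniformly bounded. They are tame by Lemma~\ref{lem-T.pb}. Hence we can assume $|a(\cdot,0)|_N=1$.

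(2) After splitting the family, there are fixed $\gamma$, $i$, and $j$ with $|\pl_\tau^\gamma a^{ij}(0,0)|=1$. Let $Y$ be the $j$th column of $\pl_\tau^\gamma a(0,\cdot)$, and let $\iota$ be the standard embedding of $\R^{n-1}$ onto $\{x^i=0\}$. The maps
\[
\Theta(y^1,y'):=\exp(y^1Y)(\iota y')
\]
are tame and $|\det D\Theta(0)|=1$. Thus they are admissible, and the matrices $a_1:=\Theta^*a$ are tame. Since $\Theta^*Y=\pl_1$,
\begin{equation}\label{N.1}
\pl_1=\pl_\tau^\gamma a_1(0,\cdot)\,\omega,
\end{equation}
where the covector fields $\omega:=\Theta^*dx^j$ are tame.

(3) Let $a'$ be the block of $a_1$ obtained by deleting the first row and column. We regard it as a matrix field in $y'\in\R^{n-1}$ with the auxiliary variables $(\tau,y^1)$. The induction hypothesis gives admissible maps $\Phi'$. We set
\[
a_2:=(\mathrm{id}\times\Phi')^*a_1.
\]
The diagonal blocks of $a_2$ are $a_1^{11}\circ(\mathrm{id}\times\Phi')$ and $\Phi'^*a'$, and both are uniformly bounded. Being nonnegative, the matrices $a_2$ are uniformly bounded, hence tame by Lemma~\ref{lem-T.pb}. The map $\mathrm{id}\times\Phi'$ preserves $\pl_1$, and pulling back covectors by it preserves tameness. So \eqref{N.1} holds for $a_2$, with a tame family of covector fields.

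(4) Let $\wt a$ be a limit of matrices $a_2$, and let $\wt a'$ be its lower block. Passing to a subsequence along which the covector fields converge, we get $\pl_1\in\mathfrak g(\wt a)$. We subtract multiples of $\pl_1$ from the generators and take brackets with $\pl_1$. This shows that $\mathfrak g(\wt a)$ contains all the fields
\[
\sum_{\alpha\ge2}\pl_\tau^\delta\pl_1^l\,\wt a^{\alpha\beta}(0,y)\,\pl_\alpha,\qquad\beta\ge2.
\]
They are tangent to $\{y^1=0\}$, and their restrictions are the generators of $\mathfrak g(\wt a')$. By the induction hypothesis their brackets span $\{0\}\times\R^{n-1}$ at $0$. Together with $\pl_1$ they span $\R^n$.
\end{proof}

From now on the auxiliary variable is time, and $z=(t,x)\in\R^{1+n}$. A \emph{family of coefficients} is a set of smooth triples $(a,V,b)$ on a common cube, where $a$ is symmetric and nonnegative and $b$ is subordinate to $a$ with a common constant. A finite list of matrices may take the place of $b$.

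Such a family is \emph{of finite type} if it is bounded in $C^\infty$ and we can assign to each member time-dependent vector fields $Y_1,\dots,Y_q$ on $\R^n$ with the following properties, the numbers $q$, $\ell$, and all bounds being common to the family:
\begin{itemize}
\item[(i)] the $Y_j$ are subunit and bounded in $C^\infty$;
\item[(ii)] at each point there are $n$ commutators of $\pl_t+V,Y_1,\dots,Y_q$ of length at most $\ell$, other than $\pl_t+V$ itself, whose determinant has modulus at least $1/c$.
\end{itemize}
These commutators have no $\pl_t$ component, and the $Y_j$ count as commutators of length one. The columns of a bounded nonnegative matrix are subunit. We call the family \emph{standard} if $V=0$ and the columns of $a$ can serve as the $Y_j$.

\begin{corollary}\label{cor-N}
Let a tame family of coefficients be given, with $V=0$ and $a$ positive definite. Then there are admissible maps $\Phi_a$ such that the triples $(\Phi_a^*a,0,\Phi_a^*b)$ form a standard family.
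\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm-N} with $\tau=t$. The columns of $\pl_t^\gamma\wt a$ are commutators of $\pl_t$ with those of $\wt a$. So, for every $\wt a$ in the closure, some $n$ commutators are independent at the origin. This is an open condition, and the closure is compact. Hence (ii) holds on a common cube. Finally, the $\Phi_a^*b$ are bounded by subordination, and thus tame.
\end{proof}

\section{Operators of Finite Type}\label{sec-F}

In this section and the next, $\|\cdot\|$ is the $L_p$ norm over $\{t<t_*\}$, where $t_*\in\R$ is arbitrary. As before, $P=\pl_t+V-\Delta_a$. A family of coefficients \emph{satisfies the local estimate} if there are $\rho$, $\lambda_0$, and $c$, independent of the member and of $t_*$, such that
\begin{equation}\label{F.LE}
\|\Delta_bu\|+\lambda^{1/2}\big\||\na u|_a\big\|+\lambda\|u\|\le c\,\|(P+\lambda)u\|,
\qquad u\in C_c^\infty(Q_\rho),\quad\lambda\ge\lambda_0.
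\end{equation}

\begin{remarks}\label{rem-F}
(a) Suppose that the divergence and the norms are taken with respect to densities $\mu$, with $\log\mu$ bounded in $C^1$. Then $\Delta_bu$ changes by $b(\na\log\mu,\na u)=O(|\na u|_a)$, and the same holds for $\Delta_au$. These terms are absorbed if we increase $\lambda_0$. So \eqref{F.LE} is insensitive to such a change.

(b) Let $X$ solve $\pl_tX=V(t,X)$ with $X(0,y)=y$. The substitution $(t,y)\mapsto(t,X(t,y))$ turns $\pl_t+V$ into $\pl_t$ and transforms $a$ and $b$ as tensors. It preserves tameness and finite type. By (a), it suffices in both cases to prove \eqref{F.LE} for $V=0$.

(c) Both properties are also preserved if $a$ is replaced by $a+\ve1$, $0<\ve\le1$. Since we can let $\ve\to0$ in \eqref{F.LE}, we may assume that each $a$ is positive definite.
\end{remarks}

We need the hypoellipticity theorem of Ole\u{\i}nik and Radkevi\v c \cite{OR} (also see \cite[Section~22.2]{Hor}) in the following form.

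\begin{proposition}\label{pro-F.OR}
Let $a$ range over a standard family on $Q_\rho$, and let $\log\mu$ range over a bounded subset of $C^\infty(\overline Q_\rho)$. Given $0<\eta'<\eta\le\rho$ and $j\in\mathbb N$, there is $c$ such that
\[
\|u\|_{C^j(Q_{\eta'})}\le c\,\|u\|_{L_1(Q_\eta)}
\]
for all smooth solutions of $\pm\pl_tu=\mu^{-1}\dv(\mu a\na u)$ on $Q_\eta$.
\end{proposition}

The cited sources consider a single operator. Their commutator estimates use only bounds for finitely many derivatives of the coefficients and a representation of the coordinate fields through commutators. Both are uniform in a standard family, so the constant is uniform too.

Let $a$ be smooth and positive definite on a connected open subset $D$ of $\R\times\R^n$ or $\R\times\T^n$. We define $d(z,z')$ to be the infimum of all $r>0$ for which $z$ and $z'$ are joined by a piecewise smooth curve $(t,x)\colon[0,1]\to D$ with
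\begin{equation}\label{F.d}
|\dot t|\le r^2,\qquad a^{-1}(\dot x,\dot x)\le r^2.
\end{equation}
If two such curves, with parameters $r_1$ and $r_2$, are traversed in the times $r_i/(r_1+r_2)$, we get one with parameter $r_1+r_2$. Hence $d$ is a metric, and it induces the usual topology. Its open balls are denoted by $B(z,r)$.

\begin{lemma}\label{lem-F.B}
Let $\Psi(\tau,y)=(t+r^2\tau,\varphi(y))$ be a diffeomorphism from $Q_\rho$ onto an open subset of $D$, with $\Psi(0)=z$. Suppose that $\wt a:=r^2\varphi^*a(t+r^2\tau,\cdot)$ belongs to a given family of finite type with $V=0$. Then, with numbers depending on this family only:
\begin{itemize}
\item[\rm(i)] for each $\eta\in(0,\rho]$ there is $\delta>0$ with $B(z,\delta r)\subset\Psi(Q_\eta)$;
\item[\rm(ii)] for each $\delta>0$ there is $\eta>0$ with $\Psi(Q_\eta)\subset B(z,\delta r)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In the chart, a curve with parameter $\delta r$ satisfies $|\dot\tau|\le\delta^2$ and $|\dot y|\le c\delta$.

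(ii) Let $\sigma>0$ be small. By the Chow--Rashevskii theorem \cite{Sus}, there is a composition of flows of $\pl_\tau,Y_1,\dots,Y_q$, of total time less than $\sigma$, which leads from $0$ to $0$ and is a submersion as a function of the flow times. By the implicit function theorem, all points of some cube $Q_\eta$ are reached from $0$ in total time less than $\sigma$, and this persists under small $C^1$ perturbations of the fields. The systems $(Y_j)$ form a relatively compact set, and their limits satisfy the bracket condition. So $\eta$ can be chosen uniformly. Since the $Y_j$ are subunit, these curves satisfy \eqref{F.d} with parameter $c\sqrt\sigma\,r$.
\end{proof}

\begin{theorem}\label{thm-F}
Every family of finite type satisfies the local estimate.
\end{theorem}

\begin{proof}
We assume that $V=0$, that $a$ is positive definite, and that the family is given on $Q_{\rho_1}$ with $\rho_1\le1$.

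(1) \emph{Extension.} We embed $Q_{\rho_1}$ in $Z:=\R\times\T^n$ and fix $\zeta\in C_c^\infty(Q_{\rho_1},[0,1])$ with $\{\zeta=1\}=\overline Q_{\rho_1/2}$. We replace $a$, $b$, and $(Y_j)$ by $\zeta a+(1-\zeta)1$, $\zeta b$, and $(\zeta Y_j,(1-\zeta)\pl_i)$. The determinant condition persists near $\overline Q_{\rho_1/2}$ by continuity, and elsewhere $1-\zeta\ge1/c$. So the new family is of finite type on all of $Z$.

(2) \emph{Scaling maps.} Let $z=(t,x)\in Z$ and $0<r\le1$. For a field $F$ put $F^r(\tau,y):=F(t+r^2\tau,x+ry)$. Set $L:=4n\ell+1$ and let $F^0$ be the Taylor polynomial of degree $L-1$ of $F^r$ at the origin. For $F\in\{a,b,Y_j\}$ these polynomials form a tame family, and
\[
\|F^r-F^0\|_{C^i(Q_1)}\le c(i)r^L,\qquad i\in\mathbb N.
\]
Choose $c_1$ so that $a^\sharp:=a^0+c_1r^L1\ge a^r+r^L1$ on $Q_1$. Corollary~\ref{cor-N} yields admissible maps $\Phi$ for which the matrices $\Phi^*a^\sharp$ form a standard family. We claim that
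\begin{equation}\label{F.k}
|\kappa(\Phi)|\ge r^{2n\ell}/c.
\end{equation}
Indeed, $|Y_j^0\cdot\xi|\le c|\xi|_{a^r}+cr^L|\xi|\le c|\xi|_{a^\sharp}$. So the fields $\Phi^*Y_j^0$ are bounded, hence tame. Their commutators of length at most $\ell$, with one another and with $\pl_\tau$, are therefore bounded. On the other hand, at the origin such commutators of $\pl_\tau$ and the $Y_j^0$ agree with those of $\pl_\tau$ and the $Y_j^r$. The latter are $r^w$ times the corresponding commutators of $\pl_t$ and the $Y_j$ at $z$, with $0\le w\le2\ell$. So $n$ of them have a determinant of modulus at least $r^{2n\ell}/c$. Pulling back divides this determinant by $\kappa$, which proves \eqref{F.k}.

By \eqref{T.pb} and \eqref{F.k}, the pull-backs of $a^r-a^\sharp$ and $b^r-b^0$ are $O(r)$ in every $C^i$. The matrices $\Phi^*b^r$ are bounded by subordination. Thus the $\Phi^*b^0$ are bounded, hence tame. It follows that, for some $r_0>0$, the pairs
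\[
\wt a:=\Phi^*a^r,\qquad\wt b:=\Phi^*b^r,\qquad 0<r\le r_0,
\]
form a standard family on a cube $Q_\rho$. We decrease $r_0$ so that
\[
\Psi_{z,r}(\tau,y):=\bigl(t+r^2\tau,\ x+r\Phi(y)\bigr)
\]
maps $Q_\rho$ injectively into $Z$. Under this map $r^2\pl_t$, $r^2\Delta_a$, $r^2\Delta_b$, and $r|\na\cdot|_a$ become $\pl_\tau$, $\mu^{-1}\dv(\mu\wt a\na\cdot)$, $\mu^{-1}\dv(\mu\wt b\na\cdot)$, and $|\na\cdot|_{\wt a}$.

(3) \emph{Doubling.} The Jacobian of $\Psi_{z,r}$ is constant up to the factor $\mu$. So Lemma~\ref{lem-F.B} gives
\begin{equation}\label{F.dbl}
|B(z,2R)|\le c\,|B(z,R)|
\end{equation}
for $R\le R_0$, with a uniform $R_0>0$. Part (ii) of the lemma, applied to translations, shows that every ball of radius $R_0$ contains a Euclidean cube of fixed size. By chaining such cubes we find, for $z'=(t',x')$,
\[
|t-t'|^{1/2}\le d(z,z')\le c+|t-t'|^{1/2}.
\]
Thus $|B(z,R)|$ is comparable to $R^2$ for $R\ge R_0$, and \eqref{F.dbl} holds for all $R$.

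(4) \emph{The fundamental solution.} Each member $P$ is a uniformly parabolic operator with smooth coefficients on $Z$. Its fundamental solution $\Gamma(z,z')$ is nonnegative, is smooth for $z\ne z'$, and vanishes for $t<t'$. Off the diagonal it is annihilated by $P$ in $z$ and by $P^*$ in $z'$. Moreover,
\begin{equation}\label{F.1}
\int\Gamma\,dx=\int\Gamma\,dx'=1,\qquad t>t'.
\end{equation}
Put $K:=\Delta_b\Gamma$, the operator acting on $z$, and $R:=d(z,z')$. We claim that, for $0<t-t'\le4$,
\begin{multline}\label{F.K}
R|\na_x\Gamma|_a+R^2|K|+R^3\bigl(|\na_xK|_a+|\na_{x'}K|_a\bigr)\\
+R^4\bigl(|\pl_tK|+|\pl_{t'}K|\bigr)\le\frac{c\,(t-t')}{|B(z,R)|}.
\end{multline}
Here $a$ is evaluated at the point with respect to which we differentiate.

Since $R\le c$, the number $r:=\min\{R,r_0\}$ is comparable to $R$. Fix $\eta$ such that $\Psi_{z,r}(Q_\eta)\subset B(z,r/4)$, and likewise for $z'$. These two sets are disjoint. Consider
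\[
G:=\Gamma\bigl(\Psi_{z,r}(\cdot),\Psi_{z',r}(\cdot)\bigr)\quad\text{on }Q_\eta\times Q_\eta.
\]
By \eqref{F.1}, the integral of $\Gamma$ over $B(z',r)$ in the second variable is at most $2r^2$. By Lemma~\ref{lem-F.B} and \eqref{F.dbl}, the $L_1$ norm of $G$ in the second variable is thus at most $cr^2/|B(z,R)|$, uniformly in the first. We apply Proposition~\ref{pro-F.OR} in the second variable, and then in the first. This bounds each derivative of $G$ on $Q_{\eta/2}\times Q_{\eta/2}$ by a constant times $r^2/|B(z,R)|$.

Let $\theta:=(t-t')/r^2$. If $\theta<\eta/4$, then all derivatives of $G$ vanish at the point $((-\theta,0),(0,0))$, and the mean value theorem gains a factor $c\theta$ at the origin. If $\theta\ge\eta/4$, this factor can be inserted for free. Hence each derivative of $G$ at the origin is bounded by a constant times $(t-t')/|B(z,R)|$. Now \eqref{F.K} follows from the last sentence of step (2).

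(5) \emph{The singular integral.} Fix $\psi\in C_c^\infty(1/4,4)$ with $\sum_{j\ge0}\psi(4^js)=1$ for $0<s\le1$. For $\lambda\ge1$ and $j\ge0$ set
\[
r_j:=2^{-j},\qquad\psi_j(s):=\psi(4^js)e^{-\lambda s},\qquad K_j:=\psi_j(t-t')K.
\]
Then $|\psi_j|+r_j^2|\psi_j'|\le c$, uniformly in $\lambda$, and $R\ge r_j/2$ on the support of $K_j$. Summing over dyadic shells we get from \eqref{F.dbl}
\begin{equation}\label{F.sh}
\int_{R\ge r}\frac{R^{-\alpha}}{|B(z,R)|}\le c(\alpha)r^{-\alpha},\qquad\alpha>0,
\end{equation}
the integral being taken in either variable. The kernels $K_j$ and their transposes satisfy
\begin{gather}
\int\bigl(1+d(z,z')/r_j\bigr)|K_j(z,z')|\,dz\le c,\label{F.a}\\
\int|K_j(z,z')-K_j(z,z'')|\,dz\le c\,d(z',z'')/r_j,\label{F.b}\\
\int K_j(z,z')\,dz=0.\label{F.c}
\end{gather}
Indeed, \eqref{F.a} follows from \eqref{F.K} and \eqref{F.sh}. The same estimates bound the integrals of $|\na K_j|_a$ and of the time derivatives of $K_j$ by $c/r_j$ and $c/r_j^2$. Integration along a curve \eqref{F.d} then gives \eqref{F.b} if $d(z',z'')<r_j$. Otherwise \eqref{F.b} follows from \eqref{F.a}. Finally, \eqref{F.c} holds since $K$ is a divergence in $x$. For the transpose it follows from \eqref{F.1} and $\Delta_b1=0$.

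Let $T_j$ be the integral operator with kernel $K_j$. For $i\ge j$ the kernel of $T_iT_j^*$ is
\[
\int K_i(z,z'')\bigl(K_j(z',z'')-K_j(z',z)\bigr)\,dz''.
\]
Its $L_1$ norm is at most $cr_i/r_j$ in $z'$ and at most $c$ in $z$. By Schur's test, $T_iT_j^*$ has norm at most $c2^{-|i-j|/2}$ on $L_2(Z)$. The same holds for $T_i^*T_j$. So the partial sums of $\sum_jT_j$ are uniformly bounded on $L_2(Z)$, by the Cotlar--Stein lemma.

With $\delta:=d(z',z'')$, \eqref{F.a} and \eqref{F.b} give
\[
\sum_j\int_{d(z,z')\ge2\delta}|K_j(z,z')-K_j(z,z'')|\,dz\le c\sum_j\min\{\delta/r_j,\,r_j/\delta\}\le c,
\]
and likewise for the transposes. On a doubling metric measure space, an $L_2$ bounded operator whose kernel and transposed kernel satisfy this condition is bounded on $L_p$. The bound depends only on $p$, the doubling constant, and the two given bounds \cite[Chapter~III]{CW}. Hence the partial sums are uniformly bounded on $L_p(Z)$.

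(6) \emph{Conclusion.} Let $u\in C_c^\infty(Q_{\rho_1/2})$ and $f:=(P+\lambda)u$. For $|t|<\rho_1/2$ we have $u=\sum_j\Gamma_jf$, with uniform convergence, where $\Gamma_j$ has the kernel $\psi_j(t-t')\Gamma$. On $\{t<t_*\}$ the terms depend only on the restriction of $f$ to this set. Since $\Delta_b\Gamma_j=T_j$, step (5) gives $\|\Delta_bu\|\le c\|f\|$. By \eqref{F.K}, \eqref{F.sh}, and Schur's test,
\[
\big\||\na u|_a\big\|\le c\sum_jr_je^{-\lambda r_j^2/4}\|f\|\le c\lambda^{-1/2}\|f\|.
\]
Finally, \eqref{F.1} implies $\lambda\|u\|\le\|f\|$.
\end{proof}

\section{Operators with Analytic Coefficients}\label{sec-A}

We now remove the bracket condition. A fixed Euclidean cube may then contain arbitrarily many disjoint unit balls of the metric $d$. We estimate on each of them separately.

\begin{theorem}\label{thm-A}
Every tame family of coefficients satisfies the local estimate.
\end{theorem}

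\begin{proof}
By Remarks~\ref{rem-F} we assume that $V=0$ and that $a$ is positive definite on $D:=Q_{\rho_1}$, with $\rho_1$ small. The translates of the coefficients by the points $z=(t,x)$ of $\overline Q_{\rho_1/2}$ form a tame family. Corollary~\ref{cor-N} provides charts
\[
\Psi_z\colon Q_\rho\to D,\qquad(\tau,y)\mapsto\bigl(t+\tau,\ x+\Phi_z(y)\bigr),
\]
in which the coefficients form a standard family. By Theorem~\ref{thm-F} and Remark~\ref{rem-F}(a), the inequality in \eqref{F.LE} holds with uniform constants for $u\in C_c^\infty(\Psi_z(Q_\eta))$ if $\eta$ is small. The factor $|\kappa(\Phi_z)|^{1/p}$ appears on both sides and cancels.

By Lemma~\ref{lem-F.B} we can fix successively $\delta$, a small $\eta$, and $\sigma<\delta$, all independent of $z$ and of the member, such that
\[
B(z,3\delta)\subset\Psi_z(Q_\rho),\qquad\Psi_z(Q_\eta)\subset B(z,\delta),\qquad B(z,2\sigma)\subset\Psi_z(Q_{\eta/2}).
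\]
The lemma also gives $|B(z,3\delta)|\le|\Psi_z(Q_\rho)|\le c\,|B(z,\sigma)|$. Choose a maximal set of points $z_i\in\overline Q_{\rho_1/2}$ with mutual distances at least $2\sigma$. The balls $B(z_i,2\sigma)$ cover $\overline Q_{\rho_1/2}$, and the balls $B(z_i,\sigma)$ are disjoint. If $z'\in B(z_i,\delta)$, then
\[
B(z_i,\sigma)\subset B(z',2\delta)\subset B(z_i,3\delta).
\]
So $B(z_i,\sigma)$ fills a fixed fraction of $B(z',2\delta)$. Hence each $z'$ lies in at most $c$ of the balls $B(z_i,\delta)$.

Fix $\zeta\in C_c^\infty(Q_\eta)$ equal to $1$ on $Q_{\eta/2}$, and put $\zeta_i:=\zeta\circ\Psi_{z_i}^{-1}$. Computing in the chart we see that $|\na\zeta_i|_a+|P\zeta_i|\le c$. Therefore, for $u\in C_c^\infty(Q_{\rho_1/2})$,
\[
|(P+\lambda)(\zeta_iu)|\le c\bigl(|(P+\lambda)u|+|\na u|_a+|u|\bigr)1_{B(z_i,\delta)}.
\]
We apply \eqref{F.LE} to $\zeta_iu$, which equals $u$ on $B(z_i,2\sigma)$, and add the $p$th powers. This bounds the left side of \eqref{F.LE} by
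\[
c\bigl(\|(P+\lambda)u\|+\big\||\na u|_a\big\|+\|u\|\bigr).
\]
The last two terms are absorbed for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-I.loc}]
Let $S:=V-\Delta_a$ and $x_0\in K$. We introduce two new variables $t$ and $s$, and consider near $(t,s,x)=(0,0,x_0)$ the operator
\[
\pl_t-\pl_s^2+(1+s)S.
\]
In case (i) its coefficients form a tame family with one member. In case (ii) they are of finite type, since $\pl_s$ and the columns of $a$ are subunit and $[\pl_s,\pl_t+(1+s)V]=V$. We apply \eqref{F.LE} to $\chi(t,s)u(x)$ with a fixed cut-off function $\chi$. For $u$ supported near $x_0$ and large $\lambda$ this gives
\[
\|\Delta_bu\|_p+\lambda^{1/2}\big\||\na u|_a\big\|_p\le c\bigl(\|Su\|_p+\lambda\|u\|_p\bigr).
\]
Now we use a finite partition of unity on $K$. The commutator terms are $O(|\na u|_a+|u|)$, and we absorb the gradient by fixing $\lambda$ large. The estimate for $Vu=Su+\Delta_au$ follows by taking $b=a$.
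\end{proof}

\section{Degenerate Problems on Uniformly Regular Riemannian Manifolds}\label{sec-M}

Let $(M,g)$ be a uniformly regular Riemannian manifold without boundary \cite{Ama17,Ama20}. Thus $M$ has an atlas of finite multiplicity whose charts map onto $Q_1$, and the preimages of some smaller cube $Q_{r}$ still cover $M$. The transition maps and the local representations of $g$ are uniformly bounded with all their derivatives, and the latter are uniformly positive definite. Divergence and $L_p$ norms now refer to $g$, and $g^*$ is the induced metric on covectors.

Let $V$ be a vector field and let $a=b_1,b_2,\dots,b_N$ be contravariant $2$-tensors, all smooth on $I\times M$. We suppose that $a$ is symmetric and nonnegative and that the $b_j$ are subordinate to it. For each $z\in J\times M$ we choose a chart in which the space component of $z$ lies in $Q_r$, and translate $z$ to the origin. Our hypothesis is:
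\begin{equation}\label{M.H}
\begin{gathered}
\text{the resulting local representations of }(a,V,b_1,\dots,b_N)\text{ form}\\
\text{the union of a tame family and a family of finite type.}
\end{gathered}
\end{equation}
It holds, in particular, for analytic data on a closed analytic manifold.

We put $\cD:=C_c^\infty((0,T]\times M)$ and let $\E$ be the completion of $\cD$ with respect to
\[
\|u\|_\E:=\|(\pl_t+V)u\|_p+\sum_j\|\Delta_{b_j}u\|_p+\big\||\na u|_a\big\|_p+\|u\|_p.
\]
The operators involved are closable, so $\E\subset L_p(J\times M)$. Weak solutions of $Pu=f$, $u(0)=0$, are defined with test functions in $C_c^\infty([0,T)\times M)$. We also consider
\[
\cP:=\pl_t+V-\sum_j\beta_j\Delta_{b_j}+Y+\beta_0,
\]
where
\begin{equation}\label{M.c}
\begin{aligned}
\text{(i)}\quad&\beta_1,\dots,\beta_N\text{ are bounded and uniformly continuous on }I\times M;\\
\text{(ii)}\quad&\beta_j=0\text{ unless $b_j$ is symmetric, and }\textstyle\sum_j\beta_jb_j\ge a/c;\\
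\text{(iii)}\quad&Y\text{ is a measurable subunit vector field, and }\beta_0\in L_\infty.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm-M}
Let \eqref{M.H} and \eqref{M.c} be satisfied. Then $\cP$ is an isomorphism from $\E$ onto $L_p(J\times M)$. Moreover, every weak solution of $Pu=f$, $u(0)=0$, with $f\in L_p(J\times M)$ belongs to $\E$ and equals $P^{-1}f$.
\end{theorem}

\begin{proof}
(1) Let $\Delta$ be the Laplace--Beltrami operator. We first show that
\begin{equation}\label{M.ap}
\|u\|_\E+\ve\|\Delta u\|_p\le c\,\|(\cP-\ve\Delta)u\|_p,\qquad u\in\cD,\quad0\le\ve\le1.
\end{equation}
Put $a_\ve:=a+\ve g^*$ and
\[
N_\lambda(u):=\sum_j\|\Delta_{b_j}u\|_p+\ve\|\na^2u\|_p+\lambda^{1/2}\big\||\na u|_{a_\ve}\big\|_p+\lambda\|u\|_p.
\]
In the coordinates chosen at $z\in J\times M$ set
\[
a_z:=\sum_j\beta_j(z)b_j+\ve g^*(z),
\]
where $g^*(z)$ is regarded as a constant matrix. By subordination and uniform continuity, $a_\ve/c\le a_z\le ca_\ve$ on a cube of uniform size. So the $b_j$ and the matrices $\ve e_i\otimes e_l$ are subordinate to $a_z$. As $z$ and $\ve$ vary, these data, together with $V$, again form the union of a tame family and a family of finite type.

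Theorems \ref{thm-F} and~\ref{thm-A}, with $t_*$ corresponding to $T$, give
\[
N_\lambda(u)\le c\,\|(\pl_t+V-\Delta_{a_z}+\lambda)u\|_p
\]
for large $\lambda$, if $u\in\cD$ is supported in a small cube $Q_\delta$ about $z$. Replacing $\pl_t+V-\Delta_{a_z}$ by $\cP-\ve\Delta$ causes an error of at most $c(\omega(\delta)+\lambda^{-1/2})N_\lambda(u)$, where $\omega$ is a common modulus of continuity of the $\beta_j$ and of the local representations of $g^*$. We fix $\delta$ small and absorb the error for large $\lambda$.

Next we take a partition of unity with uniformly bounded derivatives and finite multiplicity, subordinate to such cubes. Its commutators with $\cP-\ve\Delta$ and with the second order terms of $N_\lambda$ are $O(|\na u|_{a_\ve}+|u|)$. Adding $p$th powers and increasing $\lambda$ once more, we get
\[
N_\lambda(u)\le c\,\|(\cP-\ve\Delta+\lambda)u\|_p,\qquad u\in\cD.
\]
We apply this to $e^{-\lambda t}u$ with $\lambda$ fixed and recover $(\pl_t+V)u$ from the equation. This proves \eqref{M.ap}.

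(2) For $\ve>0$ the operator $P-\ve\Delta$ is uniformly parabolic, and its coefficients are bounded with all their derivatives. By Amann's theorem \cite{Ama17} it maps
\[
\bigl\{\,u\in L_p(J,W_p^2(M))\cap W_p^1(J,L_p(M))\ ;\ u(0)=0\,\bigr\}
\]
isomorphically onto $L_p(J\times M)$, and $\cD$ is dense in this space. Given $f\in L_p$, choose $u_\ve\in\cD$ with $\|(P-\ve\Delta)u_\ve-f\|_p\le\ve$. By \eqref{M.ap}, both $u_\ve$ and $\ve\Delta u_\ve$ are bounded in $L_p$. Hence $\ve\Delta u_\ve\to0$ in the sense of distributions, and thus weakly in $L_p$. So $Pu_\ve\to f$ weakly, and the subspace $P\cD$ is dense in $L_p$. Together with \eqref{M.ap} for $\ve=0$, this shows that $P\colon\E\to L_p$ is an isomorphism.

The operators $(1-s)P+s\cP$, $0\le s\le1$, satisfy \eqref{M.c} uniformly. The method of continuity proves the first assertion.

(3) After reversal of time, $P^*=-\pl_t-V-\Delta_a-\dv V$ satisfies our hypotheses. By the first assertion for the dual exponent $p'$, it maps $C_c^\infty([0,T)\times M)$ onto a dense subspace of $L_{p'}$. Hence weak solutions are unique. Since $P^{-1}f$ is one, the proof is complete.
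\end{proof}

Non-integer rates of strong boundary degeneration are covered as well.

\begin{example}
Let $\Omega$ be a bounded domain with analytic boundary, $y$ the distance to $\pl\Omega$, and $s\ge1$. As in \cite{Ama20}, equip $\Omega$ with a uniformly regular metric which equals $y^{-2s}dy^2+g_{\pl\Omega}$ near $\pl\Omega$. Let $a$ be smooth and positive definite in $\Omega$. Suppose that near the boundary the components of $a$, $V$, and the $b_j$ in the frame $(y^s\pl_y,\pl_q)$ are analytic functions of $(t,y^{\gamma_1},\dots,y^{\gamma_l},q)$, up to and including $y=0$. Here the $\gamma_i>0$ are arbitrary and $q$ denotes analytic coordinates on $\pl\Omega$.

In the arclength coordinate $\sigma$ centered at $y_0$ we have $y=y_0\phi$, where $\pl_\sigma\phi=y_0^{s-1}\phi^s$ and $\phi(0)=1$. So $y^{\gamma_i}=y_0^{\gamma_i}\phi^{\gamma_i}$ is analytic in $\sigma$ and in the bounded parameters $y_0^{\gamma_i}$ and $y_0^{s-1}$. Hence \eqref{M.H} holds. In \cite{Ama20} the matrix of $a$ in this frame has to be uniformly positive definite. Here its eigenvalues may tend to zero at different rates, and these rates may vary along the boundary.
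\end{example}

\section{Domains with Corners}\label{sec-C}

We return to the setting of the introduction and remove the boundary by the familiar device of viewing each $h_i$ as the square of a radial variable. Put
\[
M:=\bigl\{\,(x,w)\in U\times\mathbb C^k\ ;\ |w_i|^2=h_i(x),\ 1\le i\le k\,\bigr\},\qquad\pi(x,w):=x.
\]
The torus $\T^k$ acts on $M$ by rotating the $w_i=\sqrt{h_i}\,e^{i\theta_i}$, and the quotient is $\oO$. Suppose that exactly $h_1,\dots,h_l$ vanish at a point of $\oO$, and complete them to analytic coordinates $(h_1,\dots,h_l,x')$. Then $(w_1,\dots,w_l,x',\theta_{l+1},\dots,\theta_k)$ are coordinates on $M$. So $M$ is a closed analytic manifold.

Since $dh_i\,d\theta_i$ is twice the area element of the $w_i$-plane, $dx\,d\theta$ extends to a positive analytic density on $M$. We fix an analytic metric $g$ with this volume density by changing the induced metric conformally.

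On $\pi^{-1}(\Omega)=\Omega\times\T^k$ we define $\wh V:=V$ and, for $b$ subordinate to $a$,
\[
\wh b:=b+\sum_{i=1}^k\frac{b(\na h_i,\na h_i)}{4h_i^2}\,\pl_{\theta_i}\otimes\pl_{\theta_i}.
\]

\begin{lemma}\label{lem-C}
Assume \eqref{I.ass}, and let $b$ be analytic and subordinate to $a$. Then $\wh V$, $\wh a$, and $\wh b$ extend analytically to $I\times M$ and are $\T^k$-invariant. Moreover, $\wh a\ge0$ and $\wh b$ is subordinate to $\wh a$.
\end{lemma}

\begin{proof}
By \eqref{I.ass}(iii) and subordination, $b\na h_i$, $b^\top\na h_i$, and $V\cdot\na h_i$ vanish on the $i$th face. So they are analytically divisible by $h_i$. In the coordinates above, $V$ is therefore an analytic combination of the fields $h_i\pl_{h_i}$, $i\le l$, and $\pl_{x'}$. Likewise, $b$ is an analytic combination of tensor products of these fields and of the tensors $h_i\pl_{h_i}\otimes\pl_{h_i}$. The coefficient of the last tensor can be taken to be $b(\na h_i,\na h_i)/h_i$.

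Now $2h_i\pl_{h_i}$ is the Euler field of the $w_i$-plane, and
\[
4h_i\,\pl_{h_i}\otimes\pl_{h_i}+h_i^{-1}\pl_{\theta_i}\otimes\pl_{\theta_i}
\]
is its Euclidean metric on covectors. This proves analyticity. The remaining assertions follow on $\pi^{-1}(\Omega)$ from the definition and the Cauchy--Schwarz inequality, and on $M$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-I.MR} and Remark~\ref{rem-I}(a)]
For $\wh u:=u\circ\pi$ we have
\[
\Delta_{\wh b}\wh u=(\Delta_bu)\circ\pi,\qquad\wh V\wh u=(Vu)\circ\pi,\qquad|\na\wh u|_{\wh a}=|\na u|_a\circ\pi.
\]
Up to a constant factor, $u\mapsto\wh u$ is an isometry from $L_p(J\times\Omega)$ onto the invariant functions in $L_p(J\times M)$. The smooth invariant functions on $J\times M$ are the lifts of the elements of $C^\infty(J\times\oO)$, because a smooth function which is radial in each $w_i$ is a smooth function of the $|w_i|^2$ \cite{Sch}. Averaging test functions over $\T^k$, we see that $u$ is a weak solution of \eqref{I.P} iff $\wh u$ is a weak solution of the lifted problem.

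By Lemma~\ref{lem-C}, Theorem~\ref{thm-M} applies on $M$. If the right side is invariant, then so is the solution, by uniqueness. Its smooth approximations can be averaged, since the norm of $\E$ is invariant. This proves Theorem~\ref{thm-I.MR}.

The operator in Remark~\ref{rem-I}(a) lifts to an invariant operator satisfying \eqref{M.c}. So the same argument applies to it. In the autonomous case with $V=0$, the elements of the space displayed in that remark are weak solutions. Conversely, Theorem~\ref{thm-I.MR} with $b=a$ shows that every weak solution lies in this space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-I}]
(i) Let $\wt a\le ca$. For $u\in C^\infty(\oO)$ we apply \eqref{I.est} to $tu(x)$ and obtain
\[
\|\Delta_{\wt a}u\|_p\le c\bigl(\|\Delta_au\|_p+\|u\|_p\bigr).
\]
This gives the inclusion. Conversely, the inclusion implies this estimate by the closed graph theorem, and then $\wt a\le ca$ follows as in Remark~\ref{rem-I}(b).

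(ii) Suppose that $u,v\in L_p(\Omega)$ satisfy $\int u\Delta_a\varphi=\int v\varphi$ for all $\varphi\in C^\infty(\oO)$. Then $tu$ is the weak solution of \eqref{I.P} with $f=u-tv$. Integrating its smooth approximations over $J$, we find $u\in W_p^2(\Omega;a)$. Applied to $a+\wt a$, this shows that the intersection is contained in $W_p^2(\Omega;a+\wt a)$. The other inclusion follows from (i).

(iii) The argument in (ii), used on $M$ with $p=2$, shows that the closure $A$ of $-\Delta_{\wh a}|C^\infty(M)$ is self-adjoint. Hence the elliptic operators $A_\ve:=-\Delta_{\wh a+\ve g^*}$ converge to $A$ in the strong resolvent sense as $\ve\to0$.

In finitely many analytic charts, the matrices $(\wh a+\ve g^*)(x+ry)$, with $x\in M$ and $0<\ve,r\le1$, form a tame family of functions of $y$. Let $\Phi$ be the maps given by Corollary~\ref{cor-N}. For $0<t\le1$ and $r:=\sqrt t$ we apply Proposition~\ref{pro-F.OR} to
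\[
(\tau,y)\mapsto\bigl(e^{-t(1+\tau)A_\ve}f\bigr)\bigl(x+r\Phi(y)\bigr).
\]
This function is bounded by $\|f\|_\infty$, by the maximum principle. Its $\tau$-derivative at the origin gives
\[
t\,\|A_\ve e^{-tA_\ve}f\|_\infty\le c\,\|f\|_\infty.
\]
We let $\ve\to0$ and use duality. Thus $e^{-tA}$ is a contraction semigroup on $L_1(M)$, and $tAe^{-tA}$ is bounded on $L_1(M)$ uniformly for $0<t\le1$. So this semigroup is analytic. Restriction to invariant functions completes the proof.
\end{proof}

\end{document}
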